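\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4}

\newcommand{\Z}{\mathbb Z}
\newcommand{\CC}{\mathcal C}
\newcommand{\II}{\mathcal I}
\newcommand{\EE}{\mathcal E}
\newcommand{\FF}{\mathcal F}
\newcommand{\GG}{\mathcal G}
\newcommand{\KK}{\mathcal K}
\newcommand{\RR}{\mathcal R}
\newcommand{\WW}{\mathcal W}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\title{Traps and heat kernel decay on percolation clusters\\ of transitive graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent
{\bf Short title}: Traps on percolation clusters.

\noindent
{\bf Abstract}: we determine, up to constants in the exponent, the almost sure and the averaged decay of the heat kernel on the infinite clusters of supercritical Bernoulli percolation, on every unimodular transitive graph. The decay is the slower of two rates: that of the ambient graph, and an explicit rate produced by traps. On the lamplighter group it is $\exp(-\Theta((t/\log t)^{1/3}))$, which is strictly slower than on the group itself. On $\Z^d$, and on all transitive graphs of polynomial growth, we also find the exact order of the tail of the random time after which the bound $c_1t^{-d/2}$ of Mathieu and Remy holds.

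\section{Introduction}

We state the result for general graphs first, and then a finer one for polynomial growth.

\subsection{Percolation on a transitive graph}

Let $G$ be an infinite, connected, transitive graph of finite degree $D$, with a root $o$. We assume that $G$ is unimodular, as are all Cayley graphs and all amenable transitive graphs. Fix $p\in(p_c,1)$. Let $\omega$ be bond percolation of parameter $p$, with law $Q$ and expectation $E$. Write $\CC_x$ for the cluster of $x$, $\CC=\CC_o$, $\II$ for the union of the infinite clusters, and $\theta=Q[o\in\II]$.

The walk $X$ crosses each open edge at rate $1$. Its law is $P^\omega_x$, and $p^\omega_t(x,y)=P_x^\omega[X_t=y]$. Up to a factor $D$ in time, this is the walk of \cite{MR}. The kernel of the walk on $G$ itself is $p_t(x,y)$.

For a finite set $S$, let $\partial S$ be its edge boundary in $G$. Define
\[
V(L)=\max\{|S|:\ |\partial S|\le L\},\qquad
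\ell(t)=\min\{L\in\mathbb N:\ L^2V(L)\ge t\},
\]
\[
m(t)=\min\{-\log p_t(o,o),\ \ell(t)\}.
\]
Constants $c,C>0$ depend only on $G$ and $p$, and may change from line to line.

\begin{theorem}\label{th1}
$Q$-a.s.\ on the event $o\in\II$, for large enough $t$,
\[
e^{-Cm(t)}\le p^\omega_t(o,o)\le\sup_y p_t^\omega(o,y)\le e^{-cm(t)}.
\]
For large $t$, the same bounds hold for $E[p^\omega_t(o,o);o\in\II]$ and $E[\sup_yp^\omega_t(o,y);o\in\II]$.
\end{theorem}

\paragraph{Remarks:}
\begin{itemize}
\item The function $\ell$ comes from traps. A trap is a connected set of $V(L)$ vertices attached to the rest of the cluster by a bare path of length $L$. It has probability $e^{-CL}$ and holds the walk for a time $LV(L)$. Traps have long been known to slow down walks in random media, see \cite{Vi,BBHK,HH}.
\item If $G$ has exponential growth, then $-\log p_t(o,o)\ge ct^{1/3}$ (see \cite{Wo}), so $m(t)\asymp\ell(t)$. If $G$ is also amenable, then $V(L)/L\to\infty$ and $\ell(t)=o(t^{1/3})$. Thus \emph{on every amenable transitive graph of exponential growth, percolation changes the order of $\log p_t(o,o)$}. On the lamplighter group $\Z_2\wr\Z$ we have $V(L)\asymp L\log L$, and the exponent $t^{1/3}$ becomes $(t/\log t)^{1/3}$.
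\item For nonamenable $G$ we have $m(t)\asymp t^{1/3}$. This almost sure rate is due to Hermon and Hutchcroft \cite[Corollary 1.5]{HH}, in discrete time, using Vir\'ag \cite{Vi}. Their result includes the nonunimodular graphs, which are the only transitive graphs left out here.
\item For amenable graphs of superpolynomial growth we know of no earlier sharp estimate, for any $p<1$. We do not identify the constants in the exponent.
\end{itemize}

\subsection{Polynomial growth}

Suppose that balls of radius $r$ have volume of order $r^d$, for instance $G=\Z^d$. Given $c_1$, let
\[
T=\sup\{t\ge0:\ \sup_yp_t^\omega(o,y)>c_1t^{-d/2}\},\qquad \sup\emptyset=0 .
\]
The main theorem of Mathieu and Remy \cite{MR} says that on $\Z^d$, for $c_1$ large, $T$ is a.s.\ finite when $o\in\II$.

\begin{theorem}\label{th2}
Let $\beta=(d-1)/(2d-1)$. For every large enough $c_1$, and for large enough $t$,
\[
\exp\big(-C(t/\log t)^{\beta}\big)\le Q[o\in\II,\ T\ge t]\le\exp\big(-c(t/\log t)^{\beta}\big).
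\]
\end{theorem}

\paragraph{Remarks:}
\begin{itemize}
\item On $\Z^d$, Barlow \cite{Ba} proved Gaussian bounds, and the local limit theorem was proved in \cite{BH} and quantified in \cite{DG}. In \cite{Ba,DG} the estimates hold after a random time with a stretched exponential tail of unspecified exponent. To our knowledge Theorem \ref{th2} is new even on $\Z^2$.
\item Pete \cite{Pe} derived the finiteness of $T$ on $\Z^d$ from anchored isoperimetry. Martineau and Panagiotis \cite{MP} extended anchored isoperimetry to polynomial growth.
\end{itemize}

\subsection{Isoperimetric inequalities}

Let $\Phi(n)=\min\{|\partial S|:n\le|S|<\infty\}$, so that $n>V(L)$ if and only if $\Phi(n)>L$. We write $B(x,r)$ for balls in $G$ and $B^\omega(x,r)$ for balls in the graph distance $\dist_\omega$ of $\omega$. The open edges of $\partial W$ form $\partial_\omega W$. A set is \emph{open-connected} if it is connected by the open edges inside it. We use the following known results.

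\begin{itemize}
\item[(K1)] (Gromov, Trofimov, Varopoulos, Coulhon and Saloff-Coste; see \cite{Wo,LP}.) Since $p_c<1$, one of two cases occurs. In the \emph{polynomial case}, $|B(o,r)|\asymp r^d$, $\Phi(n)\asymp n^{(d-1)/d}$ and $p_t(o,o)\asymp t^{-d/2}$ for an integer $d\ge2$. In the \emph{superpolynomial case}, $|B(o,r)|\ge c_kr^k$, $\Phi(n)\ge c_kn^{1-1/k}$ and $p_t(o,o)\le C_kt^{-k}$ for every $k$. In both cases $\Phi(n)\ge c\sqrt n$, and $cL\le V(L)\le CL^2$ for $L\ge D$.
\item[(K2)] (Diskin, Easo, Radhakrishnan, Sudakov and Tassion \cite[Theorems 1, 2]{DERST}.) At every parameter above $p_c$, for all $n\ge1$ and all finite $S\neq\emptyset$,
\[
Q[n\le|\CC|<\infty]\le e^{-c\Phi(n)},\qquad Q[S\cap\II=\emptyset]\le e^{-c\Phi(|S|)},
\]
and $Q[|\CC|<\infty,\ \CC\not\subset B(o,n)]\le e^{-cn}$. Conversely $Q[n\le|\CC|<\infty]\ge e^{-C\Phi(n)}$, by \cite[Comment 9]{EST}; see \cite[Section 1.1]{DERST}.
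\item[(K3)] (Diskin, Lichev, Radhakrishnan, Sudakov and Verhoeven \cite[Theorem 1]{DLRSV}.) The probability that $o\in\II$ and some finite open-connected $W\ni o$ has $|W|\ge n$ and $|\partial_\omega W|<c\Phi(n)$ is at most $e^{-c\Phi(n)}$.
\item[(K4)] (Gorski and Procaccia \cite[Theorem 1]{GP}.) In the polynomial case, $Q[Cr\le\dist_\omega(x,y)<\infty]\le e^{-cr}$ whenever $r\ge\dist(x,y)$.
\end{itemize}

Isoperimetry alone does not give our theorems. It allows a set of $V(L)$ vertices to be one long path, with relaxation time $V(L)^2$ instead of $LV(L)$. The next result excludes this. It is proved in Section \ref{sec-balls}.

\begin{theorem}\label{th-ball}
For all $R\ge1$, \ $Q[o\in\II,\ |B^\omega(o,R)|\le cR^2]\le Ce^{-cR}$.
\end{theorem}

\subsection{The random walk on a finite set}

Norms and inner products are those of $\ell^2$ for the counting measure. Let $\EE_\omega(f)=\sum_e\omega(e)(\nabla_ef)^2=\langle f,\Delta_\omega f\rangle$, and let $\lambda_\omega(A)$ be the minimum of $\EE_\omega(f)/\|f\|^2$ over $f$ supported on $A$. Without the index $\omega$, these symbols refer to $G$. Put $P_s=e^{-s\Delta}$ and $\Lambda(v)=\min\{\lambda(A):|A|\le v\}$.

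A second difficulty is that Cheeger's inequality is not known to be sharp on $G$. We therefore compare the eigenvalues of $\omega$ and of $G$ directly. In Section \ref{sec-FK} we prove the following Faber--Krahn inequality.

\begin{theorem}\label{th-FK}
For every large integer $L$ there is a random set $\GG_L\subset\II$, defined equivariantly from $\omega$, such that $Q[o\in\II\setminus\GG_L]\le e^{-cL}$ and the following holds.
\begin{itemize}
\item[(a)] In the polynomial case, every finite $A\subset\GG_L$ satisfies
\[
\lambda_\omega(A)\ge c\min\{|A|^{-2/d},\ 1/(LV(L))\}.
\]
\item[(b)] In the superpolynomial case, fix $\lambda$ with $L^{-5}\le\lambda\le c/(LV(L))$. With probability at least $1-e^{-L}$, every $A\subset\GG_L\cap B(o,L^5)$ with $\lambda_\omega(A)\le\lambda$ satisfies $\Lambda(C|A|)\le C\lambda$.
\end{itemize}
\end{theorem}

Theorems \ref{th1} and \ref{th2} are proved in Section \ref{sec-proofs}.

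\section{The volume of chemical balls}\label{sec-balls}

\subsection{Preliminary results}

An edge \emph{touches} a set if it has an endpoint in it. A \emph{figure} is a finite subgraph $F$ of $G$ whose vertex set $W$ contains $o$ and is connected in $G$. The subgraph $F$ itself need not be connected. Its \emph{weight} $w(F)$ is the probability that the open edges touching $W$ are exactly the edges of $F$. A \emph{contact} is an edge of $G$ between two distinct components of $F$.

Let $\FF$ be a family of figures with $n$ vertices, let $w(\FF)$ be its total weight, and let $1\le k\le n$. At most $Dn$ edges touch a figure. Changing one of them changes a probability by a bounded factor. Hence, as in \cite{Pe,Hu},
\begin{equation}\label{change}
Q[\omega\text{ differs from some }F\in\FF\text{ on at most $k$ edges touching }F]\le(Cn/k)^k\,w(\FF).
\end{equation}
The right side also bounds the total weight of the figures obtained from members of $\FF$ by changing at most $k$ edges.

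Until Section \ref{sec-balls-poly} we are in the superpolynomial case. Let $r$ be large and put $\eps=r^{-1/13}$. A component is \emph{small} if it has at most $r^4$ vertices. By (K1) and (K2),
\begin{equation}\label{small}
Q[|\CC|=j]\le e^{-\eps j}\qquad(1\le j\le r^4).
\end{equation}

\begin{lemma}\label{few}
Let $\max\{1,n/r\}\le k\le n$. Consider the figures with $n$ vertices, at most $k$ components, at most $k$ contacts, and at least $u$ vertices in small components. Their total weight is at most $\exp(Ck\log r-\eps u)$.
\end{lemma}

\begin{proof}
For a finite connected subgraph $S$, let $\tilde w(S)$ be the probability that $S$ is a cluster, multiplied by $e^{\eps|S|}$ if $S$ is small. By (\ref{small}), the sum of $\tilde w(S)$ over all $S$ containing a given vertex is at most $r^4+1$. A figure in our family, with components $F_i$, satisfies
\[
w(F)\le(1-p)^{-k}e^{-\eps u}\prod_i\tilde w(F_i).
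\]
To encode $F$, list the edges touching the component of $o$, and scan the list. Whenever the current edge leads to a new component, mark its position, and append the unlisted edges touching that component. All components are found, and the list has length at most $Dn$. Given the marked positions, the first $i$ components determine a vertex of the next one. So the products sum to at most
\[
\sum_{j\le k-1}\binom{Dn}{j}(r^4+1)^{j+1}\le(Cr^5)^k.\qedhere
\]
\end{proof}

The next lemma uses the martingale of Aizenman, Kesten and Newman \cite{AKN}. Compare \cite[Section 2.1]{Hu}.

\begin{lemma}\label{many}
Fix vertices $x_1,\dots,x_k$. The probability that their clusters are distinct, have $n$ vertices in total, and have at least $\tau$ edges of $G$ between them is at most $6\cdot2^k\exp(-c\tau^2/n)$.
\end{lemma}

\begin{proof}
Some colouring of the $x_i$ in two colours gives at least $\tau/2$ edges between the union $A$ of the red clusters and the union $A'$ of the blue ones. Fix the colouring. Let $Z_S$ be the sum of $p-\omega(e)$ over the edges touching $S$. The edges between $A$ and $A'$ are closed, so $Z_A+Z_{A'}-Z_{A\cup A'}\ge p\tau/2$. Exploring one edge at a time shows that each of the three terms is the value, at a time at most $Dn$, of a martingale with increments bounded by $1$. One of them has absolute value at least $p\tau/6$. Apply the maximal form of Azuma's inequality.
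\end{proof}

Call a finite open-connected set $W\subset\II$ \emph{$r$-fragile} if closing at most $\eps^{12}|W|$ edges can make $W$ a union of small clusters.

\begin{proposition}\label{fragile}
For large $r$ and all $n$, the probability that $o$ lies in an $r$-fragile set of size $n$ is at most $e^{-n/r}$.
\end{proposition}

\begin{proof}
At least one edge must be closed, so we may assume $\eps^{12}n\ge1$. Let $\FF$ consist of the figures with $n$ vertices and at most $2\eps^{12}n$ components, all small. By (\ref{change}) it suffices to prove $w(\FF)\le e^{-\eps^7n}$.

Put $\rho=2\lceil\eps^{-7}\rceil$. For $F\in\FF$, let $H$ be the subgraph of $G$ induced by its vertices. Choose a maximal set $N\ni o$ of vertices at mutual $H$-distances greater than $2\rho$. We split $\FF$ into three classes.

\emph{(1) $F$ has at most $\eps^2n$ contacts.} By Lemma \ref{few}, this class has weight at most $\exp(C\eps^2n\log r-\eps n)$.

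\emph{(2) $F$ has more than $\eps^2n$ contacts, and $|N|\le\eps^5n/\rho$.} Every vertex of $H$ is within $2\rho$ of $N$. So $N$ lies in a connected subset of $H$ of size at most $(4\rho+1)|N|$. Add a path of length at most $2\rho$ to each component of $F$. We get a connected set of size at most $C\eps^5n$ that contains $o$ and meets every component. There are at most $e^{C\eps^5n}$ ways to choose such a set in $G$ together with a subset $\{x_1,\dots,x_k\}$, one vertex per component. By Lemma \ref{many}, this class has weight at most $\exp(C\eps^5n-c\eps^4n)$.

\emph{(3) $|N|>\eps^5n/\rho$.} The $H$-balls of radius $\rho$ centred in $N$ are disjoint. At least half of them have at most $2\rho\eps^{-5}$ vertices. Select $\lceil\eps^5n/(2\rho)\rceil$ of these. In each one, choose a concentric ball with radius in $[\rho/2,\rho)$ and at most $4D\eps^{-5}$ boundary edges in $H$. Let $\Pi$ be the set of all these boundary edges, so that $|\Pi|\le C\eps^7n$.

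Delete $\Pi$ from $F$. Then add at most $2\eps^{12}n+|\Pi|$ edges so that the components become those of $H\setminus\Pi$. The new figure has at most $C\eps^7n$ components and contacts. The chosen concentric balls are small components of it, and they contain at least $\eps^5n/4$ vertices in total. By Lemma \ref{few} and the remark after (\ref{change}), this class has weight at most $\exp(C\eps^7n\log r-\eps^6n/4)$.

For large $r$, the three bounds sum to less than $e^{-\eps^7n}$.
\end{proof}

\subsection{Proof of Theorem \ref{th-ball} in the superpolynomial case}

Fix a large multiple $r_0$ of $8$, and let $R$ be large. Suppose that $o\in\II$ and $|B^\omega(o,2R)|\le R^3$. We shall find a large fragile set.

Let $\gamma$ be a geodesic of $\omega$ starting at $o$, with $R$ vertices. Put
\[
\gamma_r=\{x\in\gamma:\ |B^\omega(x,r)|>r^4\}.
\]
This set is empty for $R^{3/4}\le r\le R$. Let $r\le R$ be the first number of the form $8^jr_0$ with $|\gamma_r|\le R/r$. Let $N_i$ be the set of vertices within $\omega$-distance $i$ of $\gamma\setminus\gamma_r$. Since $|N_{r/4}|\le r^4|N_0|$, there is $i\in[r/8,r/4)$ with $|N_{i+1}|\le r^{32/r}|N_i|$. The set $W=N_i\cup\gamma$ is open-connected. Call $\dist_\omega(o,x)$ the \emph{level} of $x$, and close the following edges:
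\begin{itemize}
\item those of $\partial_\omega N_i$, at most $C|W|(\log r)/r$ in number;
\item those touching $\gamma_r$, at most $D|W|/r$ in number;
\item the open edges in $W$ between levels $j$ and $j+1$, for all $j$ in one residue class modulo $r/4$, chosen so that there are at most $4D|W|/r$ of them.
\end{itemize}
At most $\eps^{12}|W|$ edges have been closed, and $W$ is now a union of clusters. The points of $\gamma_r$ are isolated. Let $y,y'$ lie in one of the other clusters, within $\omega$-distance $i$ of $x,x'\in\gamma\setminus\gamma_r$ respectively. The levels of $y$ and $y'$ differ by less than $r/4$. As $\gamma$ is a geodesic from $o$, it follows that $\dist_\omega(x,x')<3r/4$. So the cluster lies in $B^\omega(x,r)$ and is small. Thus $W$ is $r$-fragile.

We claim that $|W|\ge Rr/r_0$. This is clear if $r=r_0$. Otherwise $|\gamma_{r/8}\setminus\gamma_r|\ge7R/r$, by the minimality of $r$. The $\omega$-balls of radius $r/8$ around these points lie in $W$, and each has more than $(r/8)^4$ vertices. A vertex belongs to at most $r/4+1$ of them. Hence $|W|\ge cRr^2$, and the claim follows.

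By Proposition \ref{fragile},
\[
Q[o\in\II,\ |B^\omega(o,2R)|\le R^3]\le\sum_{r\le R}\ \sum_{n\ge Rr/r_0}e^{-n/r}\le CR^2e^{-R/r_0}.\eqno\Box
\]

\subsection{Proof of Theorem \ref{th-ball} in the polynomial case}\label{sec-balls-poly}

The infinite cluster is unique, since $G$ is amenable \cite{LP}. By (K4), outside an event of probability $Ce^{-cr}$, $o\in\II$ implies $\II\cap B(o,2r)\subset B^\omega(o,Cr)$.

Let $\mathcal A$ be the event that some sphere about $o$ with radius in $(r,2r]$ has at most $\delta r$ points in $\II$. On $\mathcal A$, closing at most $D\delta r$ edges cuts $B(o,r)$ from infinity. As in \cite{ACCFR}, thin $\omega$ to a parameter $q\in(p_c,p)$. By (K2) at $q$,
\[
Q[\mathcal A]\,(1-q/p)^{D\delta r}\le e^{-cr}.
\]
So $Q[\mathcal A]\le e^{-cr}$ for small $\delta$. Outside $\mathcal A$ we have $|\II\cap B(o,2r)|\ge\delta r^2$. \hfill$\Box$

\section{The Faber--Krahn inequality}\label{sec-FK}

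\subsection{Large finite clusters have positive density}

\begin{lemma}\label{density}
There is $c_0>0$ such that, for all small $h>0$ and all $n$, with $s=h^{-1/4}$,
\[
Q[|\CC|=n,\ \|P_s\one_\CC\|^2\le c_0n]\le h^{-1}e^{-hn}.
\]
\end{lemma}

The proof adapts the sprinkled repulsion inequality of Hutchcroft \cite[Section 2]{Hu}. It also uses the idea of mid-points from \cite{DERST}, and sprinkling as in \cite{GM}.

\begin{proof}
Fix $p_c<q_0<q_1<p$. Mark each vertex independently with probability $h$. For $e\in\partial W$, let $e^+$ be its endpoint outside $W$. Let $\psi(W)$ be the expected number of $e\in\partial W$ such that $e^+$ is joined to a mark by $q_1$-percolation on $G\setminus W$.

\emph{Step 1: $\psi(\CC)$ is small.} Write $\omega=\omega_1\cup\zeta$, with independent percolations of parameters $q_1$ and $\sigma>0$. Let $\KK$ be the set of vertices joined to a mark in $\omega_1$. Put $J=\max\{D,3/\sigma\}$. Let $\mathcal A$ be the event that $\CC$ is finite, has no mark, and at least $Jhn$ edges join $\CC$ to $\KK$.

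Condition on the marks, on $\omega_1$, and on $\zeta$ outside $\partial\KK$. This determines the cluster of $o$ in $G\setminus\KK$. On $\mathcal A$, that cluster is $\CC$, and all edges between it and $\KK$ are $\zeta$-closed. Hence $\Pr[\mathcal A]\le e^{-3hn}$.

Now condition instead on $\CC=W$, where $|W|=n$ and $\psi(W)\ge2Jhn$. With probability at least $e^{-2hn}$, $W$ has no mark. Given this, the number of edges from $W$ to $\KK$ has mean $\psi(W)$ and is at most $Dn$. So it is at least $Jhn$ with probability at least $Jh/D\ge h$. Therefore
\[
Q[|\CC|=n,\ \psi(\CC)\ge2Jhn]\le h^{-1}e^{-hn}.
\]

\emph{Step 2: a hull.} Fix $W$ with $|W|=n$ and $\psi(W)\le2Jhn$. We construct $U\supset W$ with
\begin{equation}\label{hull}
|U|\le Cn,\qquad|\partial U|\le Ch^{1/3}n.
\end{equation}
Consider $q_0$-percolation on $G\setminus W$. Let $S_x$ be the cluster of $x$, and $\tau_x$ the number of edges between $S_x$ and $W$. A set of $j\le1/h$ vertices has a mark with probability at least $hj/2$. Hence
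\begin{equation}\label{sumtau}
\sum_{x\notin W}E[\tau_x;|S_x|\le1/h]=\sum_{e\in\partial W}E[|S_{e^+}|;|S_{e^+}|\le1/h]\le2\psi(W)/h\le Cn.
\end{equation}
Let $\theta_0>0$ be the percolation probability of $G$ at $q_0$, and set
\[
U=W\cup\{x\notin W:\ \Pr[|S_x|>1/h]<\theta_0/4\}.
\]
With probability at least $\theta_0$, either $S_x$ is infinite or $\tau_x\ge1$. So every $x\in U\setminus W$ has $\Pr[|S_x|\le1/h,\ \tau_x\ge1]\ge3\theta_0/4$, and (\ref{sumtau}) gives $|U|\le Cn$.

A vertex outside $U$ is joined to a mark with probability at least $c$. So at most $C\psi(W)\le Chn$ edges of $\partial U$ start in $W$. It remains to count the set $Y$ of vertices of $U\setminus W$ that have a neighbour outside $U$. Put $M=h^{-2/3}$. Each $x\in Y$ satisfies one of
\[
\text{(i) }\Pr[M<|S_x|\le1/h]\ge\theta_0/2,\qquad
\text{(ii) }\Pr[|S_x|\le M,\ \tau_x\ge1]\ge\theta_0/4.
\]

Closing the $\tau_x$ edges to $W$ turns $S_x$ into a cluster of $G$. By (K2), for small $\delta$ and $h$,
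\[
\Pr[M<|S_x|<\infty,\ \tau_x\le\delta\sqrt M]\le(1-q_0)^{-\delta\sqrt M}e^{-c\sqrt M}\le\theta_0/4.
\]
So in case (i), $x$ contributes at least $c\sqrt M$ to (\ref{sumtau}). There are at most $Cn/\sqrt M$ such $x$.

The number of $x\in Y$ satisfying (ii) is at most
\begin{equation}\label{caseii}
CM\sum_{e\in\partial W}\Pr[|S_{e^+}|\le M,\ S_{e^+}\cap Y\ne\emptyset].
\end{equation}
Let $S$ be a set of at most $M$ vertices that meets $Y$. By Harris' inequality, a vertex of $Y$ is joined to a mark with probability at least $c$. The set $S$ has a mark with probability at most $hM=h^{1/3}$. So with probability at least $c/2$, some outer neighbour of $S$ is joined to a mark in $G\setminus(W\cup S)$. This event is independent of $\{S_{e^+}=S\}$. When the parameter is raised to $q_1$, the edge from $S$ to that neighbour opens with probability at least $q_1-q_0$. Thus (\ref{caseii}) is at most $CM\psi(W)\le Ch^{1/3}n$. This proves (\ref{hull}).

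\emph{Step 3: conclusion.} We have
\[
\langle P_s\one_W,\one_{U^c}\rangle\le\langle\one_U,(1-P_s)\one_U\rangle\le s|\partial U|\le n/2 .
\]
So $\langle P_s\one_W,\one_U\rangle\ge n/2$, and $\|P_s\one_W\|^2\ge n^2/(4|U|)>c_0n$.
\end{proof}

\subsection{Good vertices, and the polynomial case}

Let $K$ be a large constant, $L$ a large integer, and $s=L^{1/12}$. Define $\GG_L$ as the set of $x\in\II$ with the following properties.
\begin{itemize}
\item[(G1)] Every finite open-connected $W\ni x$ with $|W|>V(L)$ has $|\partial_\omega W|\ge c\Phi(|W|)$.
\item[(G2)] $|B^\omega(x,KL)|>V(L)$.
\item[(G3)] Every finite open-connected $W\ni x$ with $|W|\ge L^2$ and $|\partial_\omega W|\le L^{-1/2}|W|$ has $\|P_s\one_W\|^2>c_0|W|$.
\end{itemize}
By (K3) and $\Phi(n)\ge c\sqrt n$, the probability that $o\in\II$ fails (G1) is at most $Ce^{-cL}$. The same holds for (G2), by Theorem \ref{th-ball} and $V(L)\le CL^2$. For (G3), use (\ref{change}) and Lemma \ref{density} with $h=L^{-1/3}$, which give the bound
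\[
\sum_{n\ge L^2}L^{1/3}\exp(CnL^{-1/2}\log L-nL^{-1/3})\le e^{-L}.
\]
Hence $Q[o\in\II\setminus\GG_L]\le e^{-cL}$.

\begin{lemma}\label{notraps}
Let $A\subset\GG_L$ be finite, with $\lambda_\omega(A)\le1/(4KLV(L))$. There is $f\ge0$ supported on $A$, with $\|f\|=1$ and $\EE_\omega(f)\le4\lambda_\omega(A)$, such that every open component of every set $\{f>u\}$, $u\ge0$, has more than $V(L)$ vertices.
\end{lemma}

\begin{proof}
Let $\phi\ge0$ be a normalized minimizer for $\lambda_\omega(A)$. Call a set \emph{large} if it has more than $V(L)$ vertices. Define $\phi_*\ge0$ by requiring that, for each $u>0$, $\{\phi_*\ge u\}$ is the union of the large open components of $\{\phi\ge u\}$. Put $g=\phi-\phi_*\ge0$.

If $xy$ is open and $\phi(x)\ge\phi(y)$, then integrating over $u$ gives
\[
0\le\phi_*(x)-\phi_*(y)\le\phi(x)-\phi(y).
\]
So $\EE_\omega(\phi_*)$ and $\EE_\omega(g)$ are both at most $\lambda_\omega(A)$.

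Suppose $g(x)>0$. The open component $S$ of $x$ in $\{\phi>\phi_*(x)\}$ is not large. Let $y\notin S$ be joined to $S$ by an open edge. Then $\phi(y)\le\phi_*(x)$. So either $\phi(y)=0$, or the component of $x$ in $\{\phi\ge\phi(y)\}$ is large and contains $y$. In both cases $g(y)=0$. Thus no open component $S'$ of $\{g>0\}$ is large.

By (G2), each $x\in S'$ is joined to the complement of $S'$ by an open path of length at most $KL$. So $g(x)^2\le KL\,\EE_\omega(g\one_{S'})$. Summing over $x$ and $S'$ gives $\|g\|^2\le KLV(L)\EE_\omega(g)\le1/4$. Take $f=\phi_*/\|\phi_*\|$.
\end{proof}

For this $f$, let $\sum_W$ denote a sum over the open components of $\{f^2>u\}$. The co-area formula and the Cauchy--Schwarz inequality give
\begin{equation}\label{coarea}
\int_0^\infty\sum_W|W|\,du=1,\qquad
\int_0^\infty\sum_W|\partial_\omega W|\,du\le\sqrt{8D\lambda_\omega(A)}.
\end{equation}
In the polynomial case, (G1) gives $|\partial_\omega W|\ge c|A|^{-1/d}|W|$ for each of these $W$. So $\lambda_\omega(A)\ge c|A|^{-2/d}$ whenever the lemma applies. This proves Theorem \ref{th-FK}(a).

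\subsection{The averaged resolvent}

For the rest of this section we are in the superpolynomial case. Let $\RR_\omega=\lambda(\lambda+\Delta_\omega)^{-1}$. This operator is symmetric and Markovian, and it acts separately on each cluster. Let $\Gamma(x,y)=\int_0^\infty p_t^\omega(x,y)\,dt$. In Appendix \ref{app-green} we show that
\begin{equation}\label{green}
Q[o\in\II,\ \Gamma(o,o)>L]\le Ce^{-cL}.
\end{equation}

\begin{lemma}\label{average}
Let $\lambda>0$, and let $g\ge0$ be deterministic with $\|g\|\le1$. There is a function $\bar u\ge E[\one_\II\RR_\omega g]$ with $\|\bar u\|\le C$ and $\EE(\bar u)\le C\lambda$.
\end{lemma}

\begin{proof}
Put $u=\RR_\omega g$. Then $u\ge0$, $\|u\|\le1$ and $\EE_\omega(u)\le\lambda$. Let $\pi x$ be a point of $\II$ closest to $x$ in $G$, with ties broken by a fixed rule. Define
\[
\bar u(x)=E[u(\pi x)].
\]
Clearly $\bar u\ge E[\one_\II u]$. By (K1) and (K2), $Q[\dist(x,\pi x)\ge j]\le Ce^{-cj^2}$. Hence
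\[
\bar u(x)\le C\sum_ae^{-c\dist(x,a)^2}E[u(a)^2]^{1/2}.
\]
Balls grow at most exponentially, so Schur's test gives $\|\bar u\|\le C$.

For vertices $a,b$, fix a geodesic $\gamma$ of $G$ between them. Let $\omega'=\omega\cup\gamma$ and $u'=\RR_{\omega'}g$. Then
\[
u-u'=(\lambda+\Delta_\omega)^{-1}(\Delta_{\omega'}-\Delta_\omega)u',\qquad
0\le(\lambda+\Delta_\omega)^{-1}(z,\cdot)\le\Gamma(z,z).
\]
Therefore $|u(z)-u'(z)|\le\Gamma(z,z)\sum_{e\in\gamma}|\nabla_eu'|$ for every $z\in\II$. For $a,b\in\II$ this gives
\[
|u(a)-u(b)|\le\big(1+\Gamma(a,a)+\Gamma(b,b)\big)\sum_{e\in\gamma}|\nabla_eu'|.
\]
Put $\alpha_e=E[\omega(e)(\nabla_eu)^2]^{1/2}$, so that $\sum_e\alpha_e^2\le\lambda$. The law of $\omega'$ is that of $\omega$ conditioned on $\gamma$ being open. So $E[(\nabla_eu')^2]\le p^{-|\gamma|}\alpha_e^2$ for $e\in\gamma$.

Now let $x,y$ be neighbours in $G$. H\"older's inequality with exponents $4,4,2$, together with (\ref{green}), gives
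\[
|\bar u(x)-\bar u(y)|\le C\sum_{a,b}Q[\pi x=a,\pi y=b]^{1/4}p^{-|\gamma|/2}\sum_{e\in\gamma}\alpha_e
\le C\sum_ee^{-c\dist(x,e)^2}\alpha_e .
\]
For the last step, group the pairs by $j=\max\{\dist(x,a),\dist(y,b)\}$. There are at most $C^{j+1}$ pairs for each $j$, and then $|\gamma|\le2j+1$ and $\gamma\subset B(x,3j+1)$. Schur's test gives $\EE(\bar u)\le C\lambda$.
\end{proof}

\subsection{Proof of Theorem \ref{th-FK}(b)}

Put $b=c_0^2/60$. Choose a constant $M$ with $Q[M<|\CC|<\infty]\le b$. Let $\RR^M_\omega$ equal $\RR_\omega$ on clusters with more than $M$ vertices, and zero on the others. Write $P=P_{2s}$ and $B=B(o,L^5)$. In Appendix \ref{app-conc} we show that, with probability at least $1-e^{-L}$,
\begin{equation}\label{conc}
\|\one_BP(\RR^M_\omega-E\RR^M_\omega)P\one_B\|\le b.
\end{equation}
Fix such an $\omega$. Let $A\subset\GG_L\cap B$ have $\lambda_\omega(A)\le\lambda$, and take $f$ from Lemma \ref{notraps}.

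Since $\lambda\le C/L^2$, the components with $|\partial_\omega W|>L^{-1/2}|W|$ contribute at most $CL^{-1/2}$ to the first integral in (\ref{coarea}). By (G1) and (K1), each other component has $c|W|^{9/10}\le L^{-1/2}|W|$. So it has $|W|\ge L^2$, and (G3) applies to it. Using $f(x)f(y)\ge\min\{f(x)^2,f(y)^2\}$, we get
\[
\langle f,Pf\rangle\ge\int_0^\infty\sum_W\|P_s\one_W\|^2\,du\ge c_0/2.
\]
Put $g=Pf$. As $f$ is supported on $\II$, the Cauchy--Schwarz inequality gives
\[
c_0^2/4\le\langle f,\RR_\omega^{-1}f\rangle\,\langle g,\one_\II\RR_\omega g\rangle\le5\langle g,\RR^M_\omega g\rangle .
\]
Thus $\langle g,\RR^M_\omega g\rangle\ge3b$, and (\ref{conc}) gives $\langle g,(E\RR^M_\omega)g\rangle\ge2b$.

From now on $g$ is regarded as a fixed function. Finite clusters contribute at most $\sum_xg(x)^2Q[M<|\CC_x|<\infty]\le b$ to the last quantity. Lemma \ref{average} therefore provides $\bar u$ with $\langle f,P\bar u\rangle=\langle g,\bar u\rangle\ge b$. In particular $\|\one_AP\bar u\|\ge b$. The function
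\[
\big(P\bar u-\tfrac b2|A|^{-1/2}\big)_+
\]
has norm at least $b/2$. Its support has at most $4|A|\,\|\bar u\|^2/b^2\le C|A|$ vertices. Its energy in $G$ is at most $\EE(P\bar u)\le\EE(\bar u)\le C\lambda$. Hence $\Lambda(C|A|)\le C\lambda$. \hfill$\Box$

\section{Proofs of the theorems}\label{sec-proofs}

Let $p^{\omega,A}_t$ be the kernel of the walk killed on leaving $A$. We need two standard estimates, which also hold on $G$; see \cite{Co,Wo}. First, taking the trace,
\begin{equation}\label{trace}
\sum_{x\in A}p_t^{\omega,A}(x,x)\ge e^{-t\lambda_\omega(A)}.
\end{equation}
Second, suppose that $\lambda_\omega(A)\ge\lambda$ for all $A\subset\Omega$ with $|A|\le v$. Then $z(t)=p^{\omega,\Omega}_t(x,x)$ satisfies
\begin{equation}\label{nash}
z'\le-\lambda(z-2/v),\qquad\text{and so}\qquad z(t)\le2/v+e^{-\lambda t}.
\end{equation}
Indeed, $u=p_{t/2}^{\omega,\Omega}(x,\cdot)$ has $\|u\|^2=z$, $\EE_\omega(u)=-z'$ and $|\{u>1/v\}|\le v$. Moreover $u^2\le(u-1/v)_+^2+2u/v$.

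\subsection{Upper bounds}

Let $\Omega=\GG_L\cap B(o,L^5)$, and let $\Xi$ be the $P_o^\omega$-probability that the walk is outside $\Omega$ at some time in $[0,t]$. Then
\begin{equation}\label{split}
\sup_yp_t^\omega(o,y)\le\max_xp_t^{\omega,\Omega}(x,x)+\Xi .
\end{equation}
Write $X_t=Y_{N_t}$. Here $N$ is a Poisson process of rate $D$, and $Y$ picks a uniform neighbour in $G$ and moves there if the edge is open. The kernel of $Y$ is symmetric. By the mass transport principle \cite[Chapter 8]{LP},
\[
EP_o^\omega[Y_k\in\II\setminus\GG_L]=Q[o\in\II\setminus\GG_L]\qquad\text{for every }k.
\]
Hence, for $t\le L^{9/2}$ and large $L$,
\begin{equation}\label{exit}
E[\Xi;o\in\II]\le(1+Dt)e^{-cL}+\Pr[N_t>L^5]\le e^{-c'L}.
\end{equation}
We also note that $\sup_yp_t^\omega(o,y)$ is nonincreasing in $t$.

\paragraph{Polynomial case.} Apply (\ref{nash}) with $v=4/z$ and Theorem \ref{th-FK}(a). This gives
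\[
z'\le-cz\min\{z^{2/d},\ 1/(LV(L))\}.
\]
One of the two terms is the minimum during at least half of $[0,t]$. Therefore $z(t)\le Ct^{-d/2}+e^{-ct/(LV(L))}$.

Take $L=\lfloor\delta(t/\log t)^\beta\rfloor$. Since $LV(L)\asymp L^{1/\beta}$, we get $z(t)\le Ct^{-d/2}$ for small $\delta$. By (\ref{split}), (\ref{exit}) and Markov's inequality,
\[
Q[o\in\II,\ \sup_yp_t^\omega(o,y)>Ct^{-d/2}]\le\exp\big(-c(t/\log t)^\beta\big).
\]
Summing over integer times and using monotonicity proves the upper bound of Theorem \ref{th2}. As $m(t)\asymp\log t$, the upper bounds of Theorem \ref{th1} follow too.

\paragraph{Superpolynomial case.} Write $m=m(t)$, and take $L=\ell(t)-1$. Then $L^2V(L)<t\le CL^4$ and $m\le2L$. For small $\delta$, the number $\lambda=\delta m/t$ is admissible in Theorem \ref{th-FK}(b).

On $G$, (\ref{trace}) gives $e^{-m}\ge p_t(o,o)\ge e^{-t\Lambda(v)}/v$ for every $v\ge1$. So $\Lambda(e^{m/2})\ge m/(2t)$, which exceeds $C\lambda$ if $\delta$ is small. Thus, with probability at least $1-e^{-L}$, all $A\subset\Omega$ with $|A|\le ce^{m/2}$ have $\lambda_\omega(A)>\lambda$. By (\ref{nash}), (\ref{split}) and (\ref{exit}),
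\[
E[\sup_yp_t^\omega(o,y);o\in\II]\le Ce^{-m/2}+e^{-\delta m}+Ce^{-cL}\le e^{-c'm}.
\]
By (K1), $m(t)/\log t\to\infty$, and clearly $m(t+1)\le m(t)+D$. The almost sure bound follows from Markov's inequality, the Borel--Cantelli lemma at integer times, and monotonicity.

\subsection{Traps, and the lower bound in Theorem \ref{th2}}

\begin{lemma}\label{trap}
For large $L$, with probability at least $e^{-CL}$, there is a set $A\subset\II\cap B(o,CL)$ with $|A|\le V(CL)+CL$ and $\lambda_\omega(A)\le1/(LV(L))$.
\end{lemma}

\begin{proof}
By the upper and lower bounds in (K2), there is a constant integer $J$ such that
\begin{equation}\label{blob}
Q[V(L)\le|\CC|\le V(JL),\ \CC\subset B(o,JL)]\ge e^{-CL}.
\end{equation}
Put $R=(J+1)L$. Consider the last exit from $B(o,R-1)$ of an infinite open path. It shows that some $z$ at distance $R$ from $o$ is joined to infinity outside $B(o,R-1)$ with probability at least $\theta/|B(o,R)|\ge e^{-CL}$. Fix a geodesic $o=x_0,\dots,x_R=z$ of $G$.

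Let $S$ be a value of the subgraph $\CC$ allowed in (\ref{blob}), and let $x_j$ be the last vertex of the geodesic in $S$. Let $\mathcal A_S$ be the following event:
\begin{itemize}
\item the path $x_j,\dots,x_R$ is open, and all other edges touching $x_{j+1},\dots,x_{R-1}$ are closed;
\item the remaining edges touching $S$ are as in the event $\{\CC=S\}$;
\item $z$ is joined to infinity outside $B(o,R-1)$.
\end{itemize}
The three conditions involve disjoint sets of edges, so $Q[\mathcal A_S]\ge e^{-CL}Q[\CC=S]$. On $\mathcal A_S$, the pair $(\omega,j)$ determines $S$. So the union of these events has probability at least $e^{-CL}/R$.

On $\mathcal A_S$, take $A=S\cup\{x_{j+1},\dots,x_{R-1}\}$. Consider the function that equals $1$ on $S$ and decreases linearly along the path to $0$ at $z$. It has energy $1/(R-j)\le1/L$ and squared norm at least $V(L)$.
\end{proof}

In the polynomial case, take $L=\lceil C(t/\log t)^\beta\rceil$, with $C$ so large that $LV(L)\ge10t/\log t$. The set $A$ of the lemma has $|A|\le Ct^{d/(2d-1)}\le Ct^{2/3}$. By (\ref{trace}), for large $t$, some $x\in A$ satisfies
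\[
p_t^\omega(x,x)\ge ct^{-1/10-2/3}>c_1t^{-d/2}.
\]
By transitivity, $Q[o\in\II,\ T\ge t]\ge e^{-CL}/|B(o,CL)|$. This completes the proof of Theorem \ref{th2}. \hfill$\Box$

\subsection{The lower bound in Theorem \ref{th1}}

For every finite set $S$,
\begin{equation}\label{CS}
p_t^\omega(o,o)=\sum_xp^\omega_{t/2}(o,x)^2\ge P_o^\omega[X_{t/2}\in S]^2/|S|.
\end{equation}
In the polynomial case it suffices to take $S=B(o,Dt)$. So assume the superpolynomial case. Let $t$ be large and $m=\lceil m(t)\rceil$, and note that $t\le e^m$.

\paragraph{Step 1: a set that holds the walk.} There is a deterministic set $A_0$ with
\begin{equation}\label{A0}
|A_0|\le e^{Cm},\qquad Q[\lambda_\omega(A_0\cap\II)\le Cm/t]\ge e^{-Cm}.
\end{equation}
If $m(t)=\ell(t)$, this is Lemma \ref{trap} with $L=\ell(t)$. Otherwise, apply (\ref{nash}) on $G$ with $v=4/p_t(o,o)$. It gives $\Lambda(v)\le2m/t$. So there is a normalized $\phi$, supported on a set $A_0$ of size at most $v$, with $\EE(\phi)\le2m/t$. We always have $\EE_\omega(\phi\one_\II)\le\EE(\phi)$. Since $E\|\phi\one_\II\|^2=\theta$, we have $\|\phi\one_\II\|^2\ge\theta/2$ with probability at least $\theta/2$. This proves (\ref{A0}).

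\paragraph{Step 2: pruning.} We now find a subset that holds the walk from \emph{every} starting point. Let $J$ be a large constant, and define
\[
\WW(A)=\sum_{x\in A}EP_x^\omega\big[X[0,t]\subset A,\ X[0,t]\text{ spends time at most $J^2m^2$ at each vertex}\big].
\]
Without the restriction on occupation times, the starting points $x\in\II$ contribute at least $e^{-Cm}$ to $\WW(A_0)$, by (\ref{trace}) and (\ref{A0}). The total time spent at $z$ is dominated by an exponential variable of mean $\Gamma(z,z)$. By (\ref{green}), the restriction removes at most $|A_0|^2(Ce^{-cJm}+e^{-Jm})$ from that contribution. So $\WW(A_0)\ge e^{-Cm}$ for large $J$.

Put $\eta=\WW(A_0)/(2|A_0|)$, and choose $A\subset A_0$ maximizing $\WW(A)-\eta|A|$. Then $A\neq\emptyset$. For each $z\in A$, the paths that visit $z$ contribute at least $\eta$ to $\WW(A)$. The measure $\sum_xP_x^\omega$ is stationary and invariant under time reversal. So at least half of this contribution comes from paths that visit $z$ by time $t/2$. That measure gives mass at most $1+Dt$ to the event of such a visit. The strong Markov property now yields $E\pi_z\ge e^{-Cm}$, where
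\[
\pi_z=P_z^\omega\big[X[0,t/2]\subset A,\ X[0,t/2]\text{ spends time at most $J^2m^2$ at }z\big].
\]
Consequently $Q[\pi_z\ge e^{-Cm}]\ge e^{-Cm}$ for all $z\in A$, with a larger $C$.

\paragraph{Step 3: entrances.} Let $\hat A$ be the set of vertices within distance $m$ of $A$, so that $|\hat A|\le e^{Cm}$. Let $y$ be at distance exactly $m$ from $A$. Fix a geodesic from $y$ to a closest point $z\in A$, and let $\sigma$ be its set of interior vertices. Call $y$ an \emph{entrance} if this geodesic is open and
\[
P^\omega_z[X[0,t/2]\subset A\cup\sigma]\ge e^{-Cm}.
\]
This event depends only on edges with both endpoints in $\hat A$. We claim that, for a suitable $C$, it has probability at least $e^{-Cm}$.

Start from a configuration with $\pi_z\ge e^{-Cm}$. Open the geodesic, and close all other edges touching $\sigma$. At most $Dm$ edges are changed. Kill the new walk when it leaves $A\cup\sigma$, and watch it only while it is in $A$. It moves inside $A$ as the old killed walk did. Its killing rates are no larger, except for an extra rate $1/m$ at $z$, which comes from the excursions that reach $y$. So it survives until time $t/2$ with probability at least $e^{-J^2m}\pi_z$. This proves the claim.

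\paragraph{Step 4: finding an entrance.} Let $W_1=\{o\}$ and $W_{n+1}=W_n\cup\{y_n\}$, where $y_n$ is the most likely exit point from $W_n$ for the walk started at $o$. Ties are broken by a fixed rule, and we stop if $W_n=\CC$. The point $y_n$ is determined by the edges touching $W_n$. Its exit probability is at least $1/(Dn)$.

A \emph{copy} is a set $\varphi\hat A$ with $\varphi$ an automorphism of $G$. At step $n$, suppose that some copy contains $y_n$ and is disjoint from $W_n$ and from all copies tested earlier. Then we choose one such copy and \emph{test} it, by revealing the edges inside it. None of these edges has been revealed before. Also $y_n$ is at distance exactly $m$ from $\varphi A$, since it has a neighbour outside $\varphi\hat A$. So, given the past, $y_n$ is an entrance of this copy with probability at least $e^{-Cm}$.

Suppose that $o\in\II$, and that $j$ tests are made while $W_N$ is built. Every copy that meets $W_N$ either contains $o$ or meets a tested copy. To see this, consider the first step at which $y_n$ belongs to it. By unimodularity, there is a Haar measure on the automorphism group that gives mass $1$ to each set $\{\varphi:\varphi a=x\}$. For every finite $S$, the set $\{\varphi:\varphi\hat A\cap S\ne\emptyset\}$ then has mass between $|S|$ and $|S||\hat A|$. Hence
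\[
N\le|\hat A|(1+j|\hat A|).
\]
Take $N=\lceil e^{C'm}\rceil$ with $C'$ large. Then the probability that $o\in\II$ and no test finds an entrance is at most $\exp(-e^m)$.

Suppose that $y_n$ is an entrance, with $n<N$. With probability at least $(DN)^{-1}D^{-m}e^{-Cm}$, the walk leaves $W_n$ at $y_n$, follows the geodesic, and then stays in $\varphi\hat A$ for a time $t/2$. In that case $X_{t/2}\in W_n\cup\varphi\hat A$. By (\ref{CS}),
\[
Q[o\in\II,\ p^\omega_t(o,o)<e^{-Cm}]\le\exp(-e^m)\le e^{-t}.
\]
This gives the averaged lower bound. The almost sure one follows from the Borel--Cantelli lemma and the monotonicity of $p_t^\omega(o,o)$. \hfill$\Box$

\appendix
\section*{Appendix}

\section{The Green function}\label{app-green}

We prove (\ref{green}) by the usual level set argument, which goes back to Thomassen; see \cite[Chapter 6]{LP}. It suffices to show that $\Gamma(o,o)\le KL+C$ when $o\in\GG_L$ and $L$ is large.

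Fix $\lambda>0$, and let $g=(\lambda+\Delta_\omega)^{-1}\one_{\{o\}}$. Order the vertices of $\CC$ so that the values $g_1\ge g_2\ge\cdots$ of $g$ decrease to $0$. Let $W_n$ consist of the first $n$ vertices. Each vertex of $\CC\setminus\{o\}$ has an open neighbour with a strictly larger value. So $W_n$ is open-connected and contains $o$.

The drops of $g$ across $\partial_\omega W_n$ are nonnegative, and their sum is $1-\lambda\sum_{W_n}g\le1$. In particular $g$ changes by at most $1$ across any open edge. By (G2), $g_{V(L)+1}\ge g_1-KL$.

For $n>V(L)$, (G1) and (K1) give $|\partial_\omega W_n|\ge2Dn^{3/4}$. Put $j=\lceil n^{3/4}\rceil$. Fewer than $Dn^{3/4}$ of these edges end in $W_{n+j-1}$. The others have drop at least $g_n-g_{n+j}$, so $g_n-g_{n+j}\le n^{-3/4}$. Iterating gives $g_n-g_{2n}\le2n^{-1/2}$, and so $g_{V(L)+1}\le C$. Now let $\lambda\downarrow0$. \hfill$\Box$

\section{Concentration of the smoothed resolvent}\label{app-conc}

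We prove (\ref{conc}) using the matrix Efron--Stein inequality of Paulin, Mackey and Tropp \cite[Theorem 4.2]{PMT}, in the following form. Let $Z(\omega)$ be a symmetric $N\times N$ matrix that depends on finitely many independent bits. Let $\omega^e$ be $\omega$ with the bit $e$ flipped. If $\sum_e(Z(\omega)-Z(\omega^e))^2\le\sigma^2I$ for all $\omega$, then
\begin{equation}\label{ES}
E\|Z-EZ\|^{2k}\le N(Ck\sigma^2)^k\qquad\text{for all integers }k\ge1 .
\end{equation}
We take $Z=\one_BP\RR^M_\omega P\one_B$. This matrix is bounded and continuous in $\omega$. So (\ref{ES}) extends to it, by closing all edges outside a large ball and passing to the limit.

Put $\eta=p_{4s}(o,o)$, so that $\|Pf\|^2\le\eta\|f\|_1^2$ for all $f$. By (K1), $\eta\le L^{-20}$ for large $L$. We write $\RR^M_\omega=\RR_\omega-S_\omega$ and treat the two terms separately.

For $e=xy$, let $\delta_e=\one_{\{x\}}-\one_{\{y\}}$. The resolvent identity gives
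\[
\RR_\omega-\RR_{\omega^e}=\pm\lambda^{-1}(\RR_\omega\delta_e)(\RR_{\omega^e}\delta_e)^{\mathsf T}.
\]
This matrix is symmetric. Moreover $\|P\RR_{\omega^e}\delta_e\|^2\le4\eta$ and $\sum_e\delta_e\delta_e^{\mathsf T}=\Delta\le2DI$. Therefore
\[
\sum_e\big(\one_BP(\RR_\omega-\RR_{\omega^e})P\one_B\big)^2
\le4\eta\lambda^{-2}\,\one_BP\RR_\omega\Delta\RR_\omega P\one_B\le8D\eta\lambda^{-2}I.
\]

The matrix $S_\omega-S_{\omega^e}$ has norm at most $1$. It is supported on $B_e\times B_e$, where $B_e$ is the set of vertices within distance $M$ of $e$. Since $\|P\one_{B_e}\|^2\le|B_e|\eta$ in operator norm,
\[
\sum_e\big(\one_BP(S_\omega-S_{\omega^e})P\one_B\big)^2\le C\eta\sum_e\one_BP\one_{B_e}P\one_B\le C\eta I.
\]

As $\lambda\ge L^{-5}$, we may take $\sigma^2=CL^{-10}$. With $k=L^6$, (\ref{ES}) and Markov's inequality give
\[
Q[\|Z-EZ\|>b]\le D^{L^5+1}(CL^{-4})^{L^6}\le e^{-L}.\eqno\Box
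\]

\begin{thebibliography}{99}

\bibitem{ACCFR} M.~Aizenman, J.~T.~Chayes, L.~Chayes, J.~Fr\"ohlich and L.~Russo, On a sharp transition from area law to perimeter law in a system of random surfaces, \emph{Comm. Math. Phys.} 92 (1983).

\bibitem{AKN} M.~Aizenman, H.~Kesten and C.~M.~Newman, Uniqueness of the infinite cluster and continuity of connectivity functions for short and long range percolation, \emph{Comm. Math. Phys.} 111 (1987).

\bibitem{Ba} M.~T.~Barlow, Random walks on supercritical percolation clusters, \emph{Ann. Probab.} 32 (2004).

\bibitem{BH} M.~T.~Barlow and B.~M.~Hambly, Parabolic Harnack inequality and local limit theorem for percolation clusters, \emph{Electron. J. Probab.} 14 (2009).

\bibitem{BBHK} N.~Berger, M.~Biskup, C.~E.~Hoffman and G.~Kozma, Anomalous heat-kernel decay for random walk among bounded random conductances, \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 44 (2008).

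\bibitem{Co} T.~Coulhon, Ultracontractivity and Nash type inequalities, \emph{J. Funct. Anal.} 141 (1996).

\bibitem{DG} P.~Dario and C.~Gu, Quantitative homogenization of the parabolic and elliptic Green's functions on percolation clusters, \emph{Ann. Probab.} 49 (2021).

\bibitem{DERST} S.~Diskin, P.~Easo, R.~R.~Radhakrishnan, B.~Sudakov and V.~Tassion, Supercritical sharpness of percolation, arXiv:2603.03257.

\bibitem{DLRSV} S.~Diskin, L.~Lichev, R.~R.~Radhakrishnan, B.~Sudakov and L.~Verhoeven, Anchored isoperimetry in percolation, arXiv:2610.38941.

\bibitem{EST} P.~Easo, F.~Severo and V.~Tassion, Counting minimal cutsets and $p_c<1$, \emph{Forum Math. Pi} (2025).

\bibitem{GP} C.~Gorski and E.~B.~Procaccia, Chemical distance in graphs of polynomial growth, arXiv:2507.09120.

\bibitem{GM} G.~R.~Grimmett and J.~M.~Marstrand, The supercritical phase of percolation is well behaved, \emph{Proc. Roy. Soc. London A} 430 (1990).

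\bibitem{HH} J.~Hermon and T.~Hutchcroft, Supercritical percolation on nonamenable graphs: isoperimetry, analyticity, and exponential decay of the cluster size distribution, \emph{Invent. Math.} 224 (2021).

\bibitem{Hu} T.~Hutchcroft, Transience and anchored isoperimetric dimension of supercritical percolation clusters, arXiv:2207.05226.

\bibitem{LP} R.~Lyons and Y.~Peres, \emph{Probability on Trees and Networks}, Cambridge University Press, 2016.

\bibitem{MP} S.~Martineau and C.~Panagiotis, Percolation on graphs of polynomial growth is local: analyticity, supercritical sharpness, isoperimetry, arXiv:2511.01851.

\bibitem{MR} P.~Mathieu and E.~Remy, Isoperimetry and heat kernel decay on percolation clusters, \emph{Ann. Probab.} 32 (2004).

\bibitem{PMT} D.~Paulin, L.~Mackey and J.~A.~Tropp, Efron--Stein inequalities for random matrices, \emph{Ann. Probab.} 44 (2016).

\bibitem{Pe} G.~Pete, A note on percolation on $\Z^d$: isoperimetric profile via exponential cluster repulsion, \emph{Electron. Commun. Probab.} 13 (2008).

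\bibitem{Vi} B.~Vir\'ag, Anchored expansion and random walk, \emph{Geom. Funct. Anal.} 10 (2000).

\bibitem{Wo} W.~Woess, \emph{Random Walks on Infinite Graphs and Groups}, Cambridge University Press, 2000.

\end{thebibliography}

\end{document}
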